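\documentclass[11pt,a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1,top=32mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Dm}{\langle D\rangle^{-1}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{frontmatter}

\title{3D hyperbolic Navier--Stokes equations: finite-time blow-up from smooth data and the sonic threshold}
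\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth finite-energy solutions of the unforced three-dimensional incompressible hyperbolic Navier--Stokes equations can blow up in finite time. This holds for every relaxation time $\tau$ and every viscosity $\nu$, in the whole space and in periodic domains. The threshold is the wave speed $c=\sqrt{\nu/\tau}$. At large Reynolds number, every analytic velocity field whose maximum exceeds $c$ is exponentially close in a Gevrey norm to a datum whose velocity becomes unbounded almost at once, whereas data below $c$ have a lifespan bounded from below uniformly in the Reynolds number. The proof is a cascade in which a stream amplifies a wave and the Reynolds stress of the wave creates a faster, perpendicular stream.
\end{abstract}

\begin{keyword}
3D hyperbolic Navier--Stokes equations, finite-time blow-up, Gevrey class, subcharacteristic condition.
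\MSC[2020] 35Q30, 35B44, 35L71, 76D03.
\end{keyword}
\end{frontmatter}

\section{Introduction and the main results}

The global theory of the hyperbolic Navier--Stokes equations has been developed for twenty years, always under a condition that limits the size of the data in terms of the relaxation time and the viscosity. The equations have no known coercive energy, and a basic question is whether such a condition is really needed. To our knowledge, no smooth finite-energy solution that breaks down has been found.

In this paper we construct such solutions in three dimensions (3D), and show that they lie near every analytic flow at large Reynolds number that is somewhere faster than the waves of the model. The system is
\begin{equation}\label{hns}
\left\{
\begin{aligned}
&\big(\tau\partial_t^2+\partial_t+u\cdot\nabla-\nu\Delta\big)u+\nabla\pi=0,\qquad \dv u=0,\qquad x\in\Omega,\\
&u|_{t=0}=u_0,\qquad \partial_tu|_{t=0}=u_1,
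\end{aligned}\right.
\end{equation}
where $\tau,\nu>0$, and $\Omega$ is one of $\R^3$, $\R^2\times\T$, $\R\times\T^2$, $\T^3$, with $\T=\R/\mathbb Z$. The term $\tau\partial_t^2u$ follows Cattaneo's correction of the heat equation \cite{Cat}. It makes the vorticity propagate at the finite speed
\[
c=\sqrt{\nu/\tau}.
\]
In a strip of width $\eps$ with $\tau=1$ and $\nu=\eps^2$, rescaling turns \eqref{hns} into the anisotropic system
\begin{equation}\label{thin}
\left\{
\begin{aligned}
&\big(\partial_t^2+\partial_t+u^\eps\cdot\partial_x+v^\eps\partial_y-\eps^2\Delta_x-\partial_y^2\big)u^\eps+\partial_x\pi^\eps=0,\\
&\eps^2\big(\partial_t^2+\partial_t+u^\eps\cdot\partial_x+v^\eps\partial_y-\eps^2\Delta_x-\partial_y^2\big)v^\eps+\partial_y\pi^\eps=0,\\
&\partial_x\cdot u^\eps+\partial_yv^\eps=0,
\end{aligned}\right.
\end{equation}
with $x\in\R^2$. We first recall what is known about these systems and about singularities in related ones.

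\subsection{Hyperbolic Navier--Stokes equations}
Brenier--Natalini--Puel \cite{BNP} obtained \eqref{hns} as a relaxation approximation and proved global existence in 2D when $\tau$ is small relative to the data. Paicu--Raugel \cite{PR} and Hachicha \cite{Ha} lowered the regularity and treated small data in 3D, and Ilyin--Rykov--Zelik \cite{IRZ} treated bounded planar domains. For a quasilinear variant, see \cite{RS,Sch}. In a thin strip with no-slip walls, global solutions and the hydrostatic limit were obtained in 2D by Aarach \cite{Aa} for small analytic data and by Paicu--Zhang \cite{PZ} for small Gevrey 2 data. Li--Yang \cite{LY} proved the Gevrey 2 result for the 3D system \eqref{thin} by an energy method with a shrinking radius. Their work is our starting point.

\subsection{Singularities in related models}
Blow-up is known for the hyperbolic Burgers equation \cite{Es,IRZ} and for relaxed compressible fluids in one dimension \cite{Ba,Zhao}. These arguments rest on a moment of the solution or on the steepening of a compression wave. Neither applies to \eqref{hns}, which is semilinear, and in which the pressure destroys the sign of the moments.

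For incompressible fluids, C\'ordoba--Mart\'inez-Zoroa \cite{CM} built forced singularities from a sequence of layers, each amplified by the preceding ones. Cascades of this kind have recently given blow-up for the unforced 3D Euler equations from smooth data: see the construction of OpenAI presented in \cite{Zh}, and \cite{ABC,SWZ}. OpenAI also obtained blow-up for the Navier--Stokes equations with a smooth force, using the Reynolds stress of amplified pulses. We refer to Lei--Ren \cite{LR}, who also report an unforced result announced by Alp\"oge and Buckmaster. These results do not pass to \eqref{hns}, which ceases to approximate the Navier--Stokes equations at speeds above $c$ and at lengths below $\sqrt{\nu\tau}$.

\subsection{Statement of the main results}
\noindent{\bf Notation.} We write $h(x)=\int\hat h(p)e^{ip\cdot x}dp$, where $p$ runs over the dual group. In the periodic directions $dp$ is the counting measure times the volume of a lattice cell. We put $D=-i\nabla$, $\langle p\rangle=(1+|p|^2)^{1/2}$ and $\norm h_{\cA}=\norm{\hat h}_{L^1}$. This is an algebra norm; it dominates $\norm h_{L^\infty}$ and is invariant under dilations. The Leray projection is $\PP$, with $\PP(0)=1$. Throughout,
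\[
\sigma=0.999.
\]

\begin{definition}
The Gevrey space $G^s$ is defined by the norm $\norm h_{G^s}=\norm{e^{|D|^{1/s}}h}_{L^2(\Omega)}$.
\end{definition}

Since $\norm{\PP\dv(u\otimes u)}_{H^{m-1}}\le C_m\norm u_{L^\infty}\norm u_{H^m}$, the standard theory of semilinear wave equations applies to \eqref{hns}. Divergence-free data in $H^3\times H^2$ generate a unique maximal solution on an interval $[0,T^*[$. It keeps any additional Sobolev regularity, and depends continuously on the data on compact subintervals. Moreover
\begin{equation}\label{crit}
T^*<+\infty\quad\Longrightarrow\quad\int_0^{T^*}\norm{u(t)}_{L^\infty}dt=+\infty.
\end{equation}

\begin{theorem}[Blow-up for system \eqref{hns}]\label{thmain}
Given $\delta,r_0,R>0$, there is $\gamma_*>0$ with the following property. Let $\tau,\nu>0$, and let $f\in H^\infty(\Omega)$ be a real divergence-free field such that, with $V=\norm f_{L^\infty}$,
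\[
\norm{e^{r_0|D|^\sigma}f}_{\cA}\le RV,\qquad V\ge(1+\delta)c,\qquad \gamma:=\frac{V-c}{\nu}\ge\gamma_*.
\]
Then there are real divergence-free data $u_0,u_1\in H^\infty(\Omega)$ with
\[
\norm{u_0-f}_{G^{13}}+c^{-1}\norm{u_1}_{G^{13}}\le\nu\exp\big(-\gamma^{1/12}\big)
\]
whose solution satisfies
\[
T^*\le5c^{-1}\gamma^{-10/11},\qquad \int_0^{T^*}\norm{u(t)}_{L^\infty}dt=+\infty.
\]
In particular, for all $\tau,\nu>0$ there are data in $G^{13}$ for which the solution of \eqref{hns} blows up in finite time.
\end{theorem}

For the last assertion, take for $f$ a large multiple of any nonzero divergence-free $L^2$ field with compact spectrum. One may instead fix $f$ and $c<\norm f_{L^\infty}$ and let $\nu=c^2\tau\to0$, which is the relaxation limit towards the Euler equations. Then both the perturbation and the blow-up time tend to zero. The next, elementary, result shows that the speed $c$ cannot be lowered in this statement.

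\begin{theorem}[Uniform lifespan below the wave speed]\label{thsub}
Given $\delta,R>0$, there is $T_0>0$ such that $T^*\ge T_0/c$ whenever $\nu\le c$ and the divergence-free data satisfy
\[
\norm{u_0}_{L^\infty}\le(1-\delta)c,\qquad c^{-1}\norm{u_0}_{H^4}+c^{-2}\norm{u_1}_{H^3}\le R.
\]
\end{theorem}

In a thin strip the wave speed is $\eps$, so that blow-up needs no largeness at all.

\begin{theorem}[Blow-up for system \eqref{thin}]\label{ththin}
Consider \eqref{thin} on $\R^2\times\T$. Let $(u_0,v_0)$ be divergence-free, with $u_0\ne0$ and $e^{r_0|D|}(u_0,v_0)\in L^2$ for some $r_0>0$. For every small $\eps$ there are Cauchy data at distance at most $\exp(-\eps^{-1/13})$ from $((u_0,v_0),0)$ in $G^{26}\times G^{26}$ whose solution blows up before the time $C\eps^{10/11}$. Here $C$ is independent of $\eps$.
\end{theorem}

\begin{remark}
The inequality $|u|<c$ is the subcharacteristic condition of Whitham and Liu \cite{Liu}, whose failure classically gives a linear instability. For \eqref{hns} the growth rate of this instability is bounded in the frequency, and the system is locally well-posed. Theorem \ref{thmain} shows that the instability can reproduce itself at infinitely many scales.
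\end{remark}

\begin{remark}
The general plan of adding a wave to an exact solution and passing to the limit in the data is that of \cite{Zh}, and goes back to \cite{CM}. We also use the principle of Guo--Strauss \cite{GS} that a mode growing at more than half the maximal rate controls its quadratic interactions, and a shrinking Gevrey radius as in \cite{PZ,LY}. What is specific to this paper is the cycle from stream to wave to perpendicular stream described in Section \ref{secstep}, and the anisotropic estimates that close it. The cycle needs three dimensions. Our results do not cover the 2D system or no-slip walls, and the numerical exponents have not been optimized.
\end{remark}

\section{One step of the cascade}\label{secstep}

This section contains the inductive step in the proof of Theorem \ref{thmain}. We work with the normalized system
\begin{equation}\label{eq}
\big(\partial_t^2+d\partial_t-\Delta\big)u+\PP\dv(u\otimes u)=0,\qquad\dv u=0,\qquad x\in\Omega_\la:=\la^{1100}\Omega,
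\end{equation}
where $0<d\le d_0$ and $\la$ is large. Solutions are real and belong to $C^1_tH^\infty_x$. The constants $C$ depend only on $d_0$, and $o(1)$ refers to $\la\to\infty$, uniformly in the solution. We set
\[
N=\la^{100},\quad A=\la^{110},\quad k=\la^{20},\quad K={\rm diag}(K_1,K_2,K_3)={\rm diag}\big(\la^{-250},\la^{-170},\la^{-81}\big),
\]
\[
I=[-5N,0],\qquad \psi(p)=\sum_{i=1}^3|p_i/K_i|^\sigma.
\]
The function $\psi$ is subadditive. Coordinates refer to an orthonormal frame $(e_1,e_2,e_3)$, which need not be aligned with the periods.

The mechanism is as follows. In the stream $(1+d)e_1$ a transverse wave with phase $k(x_1-t)$ grows like $e^{t/2}$. Over the interval $I$ it can therefore grow from an exponentially small size to any power of $\la$. We give it components of sizes $\la^{109}$ along $e_2$ and $\la^{82}$ along $e_3$, and an envelope depending on $Kx$. Its Reynolds stress then drives a non-oscillating flow along $e_2$ of size $K_3\la^{109+82}=A$, larger than the wave itself. This flow hardly disturbs the wave, because everything varies very slowly in $x_2$. After rescaling by $A$ and permuting the axes cyclically, it is the stream of the next step.

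Fix $s\in\,]1,1/\sigma[$ and a cutoff $\chi_0$ of Gevrey order $s$, equal to $1$ on $[-1,1]^3$ and supported in $]-2,2[^3$. Put
\[
y=(K_1x_1,K_2x_2,K_2x_3),\qquad \chi(x)=\chi_0\big(y/(2\la)\big).
\]
The repetition of $K_2$ is intended. All compactly supported functions below have supports much smaller than the periods, and we regard them as functions on $\Omega_\la$.

\begin{definition}\label{defadm}
A solution $u$ of \eqref{eq} on $[t_0,0]$, with $-\la^{1100}\le t_0\le-5N$, is \emph{$\la$-admissible} if there are an orthonormal frame and $U\in C^1(I)$ such that, on $I$,
\begin{gather}
10^{-3}\le U\le2,\qquad |U(0)-1|\le0.1,\qquad |U'|\le\la^{-1},\qquad \int_IU\,dt\ge N/2,\label{A1}\\
\norm u_{L^\infty}\le d+1.1U,\qquad\norm u_{\cA}\le\la,\qquad\norm{(e^{10\psi(D)}-1)u}_{\cA}\le\la^{-1/2},\label{A2}\\
\big\Vert e^{10\psi(D)}\big[\chi\big(u-(U+d)e_1\big)\big]\big\Vert_{\cA}\le\la^{-1/2},\label{A3}
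\end{gather}
and if moreover
\begin{equation}\label{A4}
\int_{t_0}^{-5N}\big(d+\norm{e^{|D|^\sigma}u}_{\cA}\big)dt\le N/50.
\end{equation}
\end{definition}

\begin{theorem}[Inductive step]\label{thstep}
Let $\la$ be sufficiently large in terms of $d_0$, and let $u$ be $\la$-admissible on $[t_0,0]$. Then \eqref{eq} has a solution $u+w$ on $[t_0,0]$ such that
\begin{equation}\label{first}
\norm{e^{|D|^\sigma}w(t_0)}_{L^2}+\norm{e^{|D|^\sigma}\Dm\partial_tw(t_0)}_{L^2}\le e^{-N/7}.
\end{equation}
Moreover, $u^+(t,x)=A^{-1}(u+w)(t/A,x/A)$ is a $\la^{1.1}$-admissible solution of \eqref{eq} with $d$ replaced by $d/A$.
\end{theorem}

The rest of the section proves this theorem. Cutoffs and profiles are estimated by the following lemma, proved in \ref{secap}.

\begin{lemma}\label{lembump}
Let $G\in C_c^\infty(\R^3)$ satisfy $\norm{\partial^\alpha G}_{L^1}\le C_1C_2^{|\alpha|}\alpha!^s$ for all $\alpha$. Let $L$ be diagonal with $\la^{-300}\le L_i\le K_i$, let $p_0\in\R^3$, and put $g(x)=e^{ip_0\cdot x}G(Lx)$. Then
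\[
\norm{e^{10\psi(D-p_0)}g}_{\cA}+(\det L)^{1/2}\norm{e^{10\psi(D-p_0)}g}_{L^2}\le C(C_2)\,C_1.
\]
Furthermore, with $\ell(p)=\la^{251}|p_1|+\la^{171}(|p_2|+|p_3|)$, every function $h$ on $\Omega_\la$ satisfies
\begin{equation}\label{flat}
\norm{e^{10\psi(D)}[\chi(h-h(0))]}_{\cA}\le C\norm{\ell(D)e^{10\psi(D)}h}_{\cA}.
\end{equation}
\end{lemma}

\subsection{Proof of Theorem \ref{thstep}: Energy estimates}

We let the perturbation depend on a phase $\theta\in\R/2\pi\mathbb Z$, which is only a parameter in \eqref{eq} and will finally be set to zero. For $g=\sum_jg_j(t,x)e^{ij\theta}$ we write $\bar g=g_0$ and $\tilde g=g-\bar g$. The weight
\[
\phi(j,p)=|j|^\sigma+\psi(p-jke_1)
\]
is even and subadditive in $(j,p)$. Functions of $\phi$ act as Fourier multipliers in $(\theta,x)$. For $t\in I$ set
\[
\Gamma(t)=\int_t^0U,\qquad\rho(t)=2-e^{-\Gamma(t)/10}.
\]
Then $10^{-3}|t|\le\Gamma\le10N$, $1\le\rho\le2$ and $\rho'=-\frac1{10}Ue^{-\Gamma/10}$. Define
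\begin{align*}
|g|_m&=(\det K)^{1/2}\norm{e^{\rho\phi}(1+\phi)^mg}_{L^2_{x,\theta}},\\
\norm g_{a,m}^2&=\sup_Ie^{2a\Gamma}|g|_m^2+\int_Ie^{2a\Gamma}\big(|g|_m^2+|\rho'|\,|g|_{m+1/2}^2\big)dt.
\end{align*}
These norms increase with $a$ and $m$. Since $6\sigma>4$, we have $\sum_j\int(1+\phi)^{-6}dp\le C\det K$. Hence
\begin{equation}\label{emb}
\sum_j\norm{e^{\rho\phi}\hat g_j}_{L^1}\le C|g|_3.
\end{equation}
Subadditivity and Young's inequality give $|gh|_m\le C(|g|_3|h|_m+|g|_m|h|_3)$, and so
\begin{equation}\label{alg}
\norm{gh}_{0.9,m}\le C\norm g_{0.45,m}\norm h_{0.45,m},\qquad m=3,4.
\end{equation}

\begin{lemma}\label{lemscal}
Let $P=\partial_t^2+d\partial_t-\Delta+u\cdot\nabla$ and $m\in\{3,4\}$. For real $f,g$, the solution of $Pw=f+g$ on $I$ with zero Cauchy data at $t=-5N$ satisfies
\[
\norm w_{0.8,m}+\norm{\Dm\partial_tw}_{0.8,m}\le C\norm{\Dm f}_{0.9,m-1}+C\norm g_{0.8,m}.
\]
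\end{lemma}

\begin{proof}
The computation is justified by the Galerkin truncation to $\{\phi\le n\}$, which leaves it unchanged. Put $\omega=(\det K)^{1/2}e^{\rho\phi}(1+\phi)^m\langle p\rangle^{-1}$ and
\[
X=\omega w,\qquad Y=\omega\big(\partial_tw+\tfrac d2w\big),\qquad\beta=d+1.1U,\qquad
\cE=\norm Y^2+\norm{\nabla X}^2+\tfrac{\beta^2}4\norm X^2,
\]
with norms in $L^2_{x,\theta}$. Let $\cD$ be the same expression for $\phi^{1/2}X,\phi^{1/2}Y$. The energy $\cE$ is comparable to $|w|_m^2+|\Dm\partial_tw|_m^2$, and
\begin{align*}
\cE'+2|\rho'|\cD+d\cE={}&\tfrac{d^2+\beta^2}2(X,Y)-2(u\cdot\nabla X,Y)\\
&+\tfrac{\beta\beta'}2\norm X^2-2([\omega,u]\cdot\nabla w,Y)+2(\omega(f+g),Y).
\end{align*}
Since $(u\cdot\nabla X,X)=0$ and $|u|\le\beta$, choosing the sign $\pm$ to be that of $(X,Y)$ gives
\[
2|(u\cdot\nabla X,Y)|\le\beta\big(\norm{\nabla X}^2+\norm{Y\mp\tfrac\beta2X}^2\big)=\beta\cE-\beta^2|(X,Y)|.
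\]
As $d\le\beta$, the first two terms on the right add up to at most $\beta\cE$. Next, $|\log\omega(j,p+q)-\log\omega(j,p)|\le7\psi(q)$, so \eqref{A2} gives $\norm{[\omega,u]\cdot\nabla w}\le\la^{-1/2}\norm{\nabla X}$. With \eqref{A1}, the third and fourth terms are at most $C\la^{-1/2}\cE\le0.1U\cE$. Therefore
\[
(e^{1.6\Gamma}\cE)'+e^{1.6\Gamma}\big(0.4U\cE+2|\rho'|\cD\big)\le2e^{1.6\Gamma}\Big(|\Dm f|_{m-1/2}(\cE+\cD)^{1/2}+|g|_m\cE^{1/2}\Big).
\]
We have $e^{-\Gamma/10}\le C|\rho'|$ and $|\rho'|\le0.1U$. So the right side is at most
\[
e^{1.6\Gamma}\big(0.2U\cE+|\rho'|\cD\big)+C|\rho'|e^{1.8\Gamma}|\Dm f|_{m-1/2}^2+Ce^{1.6\Gamma}|g|_m^2.
\]
Integration in time completes the proof.
\end{proof}

For vector fields we use a norm that records the size allowed to each component:
\begin{align*}
[w]_a={}&\la^{-82}\big(\norm{\tilde w_1}_{a,4}+\norm{\tilde w_3}_{a,4}\big)+\la^{-109}\norm{\tilde w_2}_{a,4}\\
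&+\la^{-84}\norm{\bar w_1}_{a,4}+\la^{16}\norm{\bar w_1}_{a,3}+\la^{-111}\norm{\bar w_2}_{a,4}+\la^{-60}\norm{\bar w_3}_{a,4}.
\end{align*}
Let $[w]'_a$ be the same sum with the indices $4,3$ replaced by $3,2$. The linearization of \eqref{eq} at $u$ is
\[
\cL w=\big(\partial_t^2+d\partial_t-\Delta\big)w+\PP(u\cdot\nabla w+w\cdot\nabla u).
\]
If $\dv w=0$, then $u\cdot\nabla w$ and $w\cdot\nabla u$ have the same divergence, and thus
\begin{equation}\label{LP}
\cL w=Pw+(2\PP-1)(w\cdot\nabla u).
\end{equation}
By \eqref{A2}, $\norm{w\cdot\nabla u}_{a,4}\le C\sum_iK_i\norm{w_i}_{a,4}$. As $u$ does not depend on $\theta$, this gives
\begin{equation}\label{low}
\norm{\tilde w\cdot\nabla u}_{a,4}\le C\la[w]_a,\qquad\norm{\bar w\cdot\nabla u}_{a,4}\le C\la^{-21}[w]_a,
\end{equation}
and hence $[(2\PP-1)(w\cdot\nabla u)]_a\le C\la^{-5}[w]_a$. The operator $P$ acts separately on each $\bar w_i$ and $\tilde w_i$. So Lemma \ref{lemscal} and a Neumann series solve $Pw+(2\PP-1)(w\cdot\nabla u)=f$ with zero data at $t=-5N$. If $\dv f=0$, then $P\dv w=0$, whence $\dv w=0$ and $\cL w=f$. We denote this solution by $\cL^{-1}f$. It satisfies
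\begin{equation}\label{lin}
[\cL^{-1}f]_{0.8}+[\Dm\partial_t\cL^{-1}f]_{0.8}\le C[\Dm f]'_{0.9}.
\end{equation}

Although the unit ball of $[\cdot]_a$ contains very large fields, the nonlinearity is small on it.

\begin{lemma}\label{lembil}
Let $w,z$ be divergence-free, with $[w]_{0.45},[z]_{0.45}\le1$. Put $S=\frac12(w\otimes z+z\otimes w)$ and $Q=\Dm\PP\dv S$. Then
\[
[Q]'_{0.9}\le C\la^{-0.9},\qquad\norm{\bar Q_2-\Dm\partial_3\bar S_{23}}_{0.9,3}\le C\la^{53}.
\]
\end{lemma}

\begin{proof}
We omit constants, and also the first index of the norms, which is $0.45$ for $w,z$ and $0.9$ for $S,Q$. Let $\fm_i=|p_i|/\langle p\rangle$ and $\fn_i=|p_i|/|p|$, with $\fn_i=1$ at $p=0$. From $\fm_i\le|p_i|^\sigma$ we get
\begin{equation}\label{m0}
\fm_2\le\la^{-169.8}\phi,\qquad\fm_3\le\la^{-80.9}\phi,\qquad\text{and}\quad\fm_1\le\la^{-249.7}\phi\ \text{ if }j=0.
\end{equation}
Moreover
\begin{equation}\label{m1}
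\fn_2\lesssim\la^{-189.8}\phi,\qquad\fm_3\le\fn_3\lesssim\la^{-100.8}\phi\qquad\text{if }j\ne0.
\end{equation}
Indeed, if $|p_1|\ge k/2$ then $\fn_i\le|2p_i/k|^\sigma$. If $|p_1|<k/2$ and $j\ne0$, then $\phi\ge(k/(2K_1))^\sigma\ge\la^{269}$ and \eqref{m1} is trivial. Each factor $\phi$ costs one unit of the index $m$.

Incompressibility gives $|\hat w_1|\le\sum_{i=2,3}\fn_i(|\hat w_1|+|\hat w_i|)$. By \eqref{m1}, $\norm{\tilde w_1}_3\lesssim\la^{-18.8}$, and thus $\norm{w_1}_3\lesssim\la^{-16}$. The same holds for $z$. The mean of a product $gh$ is $\bar g\bar h$ plus the mean of $\tilde g\tilde h$. Hence \eqref{alg} yields
\begin{gather*}
\norm S_4\lesssim\la^{222},\qquad\norm{S_{23}}_4\lesssim\la^{193},\qquad\norm{S_{33}}_4\lesssim\la^{164},\\
\norm{S_{12}}_3\lesssim\la^{95},\qquad\norm{S_{11}}_3+\norm{S_{13}}_3\lesssim\la^{66},\\
\norm{\bar S_{23}}_4\lesssim\la^{191},\qquad\norm{\bar S_{13}}_4\lesssim\la^{164},\qquad\norm{\bar S_{13}}_3\lesssim\la^{63.2}.
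\end{gather*}
Up to a factor of modulus one,
\[
\hat Q_i=\langle p\rangle^{-1}\Big(\sum_lp_l\hat S_{li}-\frac{p_i}{|p|^2}\sum_{l,n}p_lp_n\hat S_{ln}\Big),
\]
and every term with a factor $p_l$ is bounded by $\fm_l|\hat S|$. For $j\ne0$ we use
\begin{align*}
|\hat Q_2|&\lesssim\fm_2|\hat S|+|\hat S_{12}|+\fm_3|\hat S_{23}|,\\
|\hat Q_1|+|\hat Q_3|&\lesssim\fm_2|\hat S|+|\hat S_{11}|+|\hat S_{13}|+\fm_3|\hat S_{33}|.
\end{align*}
With \eqref{m0} and \eqref{m1} this gives $\norm{\tilde Q_2}_3\lesssim\la^{95}$ and $\norm{\tilde Q_1}_3+\norm{\tilde Q_3}_3\lesssim\la^{66}$.

Now let $j=0$. The coefficient of $\hat S_{33}$ in $\hat Q_3$ is $p_3(p_1^2+p_2^2)/(\langle p\rangle|p|^2)$. So the Fourier transforms of both $Q_3$ and $Q_2-\Dm\partial_3S_{23}$ are bounded by $(\fm_1+\fm_2)|\hat S|$. Therefore
\[
\norm{\bar Q_3}_3+\norm{\bar Q_2-\Dm\partial_3\bar S_{23}}_3\lesssim\la^{52.2},\qquad\norm{\bar Q_2}_3\lesssim\la^{191-80.9}=\la^{110.1}.
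\]
Finally $|\hat Q_1|\lesssim\fm_1|\hat S|+\fm_2|\hat S_{12}|+\fm_3|\hat S_{13}|$, so that
\[
\norm{\bar Q_1}_3\lesssim\la^{52.2}+\la^{83.1},\qquad\norm{\bar Q_1}_2\lesssim\la^{-27.7}+\la^{-74.8}+\la^{-17.7}.
\]
Comparing these bounds with the weights in $[\cdot]'$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thstep}: The wave packet}

Fix a real even function $\varphi$ of Gevrey order $s$, supported in $[-1,1]^3$, with $\hat\varphi\ge0$; the convolution square of an even bump will do. Then
\[
F=-\tfrac14\partial_3^2(\varphi^2)
\]
has a nonnegative Fourier transform. We normalize $\varphi$ by $F(0)=1$, so that $\norm{F(Kx)}_{\cA}=1$. With $\kappa=[U(0)(U(0)+d)]^{1/2}$, define
\[
g^0(x)=\kappa e^{ikx_1}\big(0,\ \la^{109}(\partial_3\varphi)(Kx),\ \la^{82}\varphi(Kx)\big),\qquad
W^0={\rm Re}\big(e^{i\theta-ikt-\Gamma/2}g^0\big).
\]

\begin{lemma}\label{lemwave}
There is a divergence-free field $W={\rm Re}(e^{i\theta}\mathbf w(t,x))$ on $I$, with spectrum in $\{k/2\le|p|\le2k\}$, such that
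\[
[W]_{0.45}\le C,\qquad[W-W^0]_{0.45}\le C\la^{-1/3},\qquad[\Dm\cL W]'_{0.9}\le\la^{-1},
\]
and $\norm{(\mathbf w,\partial_t\mathbf w)(-5N)}_{\cA\cap L^2}\le\la^Ce^{-0.24N}$.
\end{lemma}

\begin{proof}
We factor out a rapidly decaying envelope, so that only the region described by \eqref{A3} matters. We then use an exponential dichotomy near the frequency $ke_1$.

\smallskip\noindent{\it Step 1: a modified equation.} Let
\[
\Theta=\sum_iy_i^{102},\quad E=\chi_0(y/\la)e^{-\Theta},\quad b=\chi\nabla_x\Theta,\quad
u^\flat=(U+d)e_1+\chi\big(u-(U+d)e_1\big).
\]
Then $u^\flat=u$ near the support of $E$. We show in \ref{secap} that
\begin{equation}\label{env}
\norm{e^{10\psi(D)}E}_{\cA}\le C,\quad\norm{e^{10\psi(D)}b}_{\cA}\le C\la^{-69},\quad\norm{e^{10\psi(D)}(\nabla E+bE)}_{\cA}\le e^{-\la^{101}}.
\end{equation}
Write $\psi_k(p)=\psi(p-ke_1)$ and $|h|_{(n)}=(\det K)^{1/2}\norm{e^{n\psi_k(D)}h}_{L^2}$. Multiplication by a function $v$ has norm at most $\norm{e^{n\psi(D)}v}_{\cA}$ for $|\cdot|_{(n)}$. Let $J=\la^{100.5}$, and let $\Pi$ be the Fourier projection on $\{\psi_k\le J\}$. On this set
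\begin{equation}\label{ball}
|p-ke_1|\le3K_3J^{1/\sigma}\le\la^{-1/3}k.
\end{equation}
In Steps 1 and 2, operators act on the range of $\Pi$, and $O(\cdot)$ denotes a bound for the operator norm associated with $|\cdot|_{(4)}$.

Put $\nabla_b=\nabla-\Pi b$. Since $\nabla_b\cdot\nabla_b=\Delta+O(k\la^{-69})$ is invertible, we may define the projection
\[
\PP_b=1-\nabla_b(\nabla_b\cdot\nabla_b)^{-1}\nabla_b\cdot{}=\PP+O(\la^{-89}),
\]
which satisfies $\nabla_b\cdot\PP_b=0$. Define
\[
Ma=-(\nabla_b\cdot\nabla_b)a+\Pi\big(u^\flat\cdot\nabla_ba+a\cdot\nabla u^\flat\big),\qquad M_0=-\Delta+\Pi\,u^\flat\cdot\nabla.
\]
By \eqref{A3} and \eqref{env}, $M=M_0+O(\la^{-49})$ and $M=O(\la^{40})$. On the set \eqref{ball} we have $|\PP(p)-\PP(p')|\le C|p-p'|/k$, so \eqref{A3} gives $[M_0,\PP]=O(K_3)$. Thus $[M,\PP_b]=O(\la^{-49})$. Consequently
\[
M_1=\PP_bM\PP_b+(1-\PP_b)M(1-\PP_b)
\]
commutes with $\PP_b$ and satisfies $M_1=M_0+O(\la^{-49})$.

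\smallskip\noindent{\it Step 2: the dichotomy.} We use the norm
\[
|h|_*=\la^{-82}\big(|h_1|_{(4)}+|h_3|_{(4)}\big)+\la^{-109}|h_2|_{(4)}.
\]
In this norm scalar operators keep their bounds, and other operators lose at most a factor $C\la^{27}$. Put
\[
\mu_+=-i|D|+U/2,\qquad\mu_-=i|D|-U/2-d.
\]
Then $\mu_++\mu_-=-d$ and $\mu_+\mu_-=|D|^2+i(U+d)|D|+O(1)$. Since $M_0$ is scalar, \eqref{A3} and \eqref{ball} show that $M_1-\mu_+\mu_-$ has norm at most $Ck\la^{-1/3}$ for $|\cdot|_*$. A direct computation shows that $h=h_++h_-$ solves $(\partial_t^2+d\partial_t+M_1)h=0$ provided
\[
\partial_th_\pm=\mu_\pm h_\pm\pm H,\qquad H=(\mu_+-\mu_-)^{-1}\Big[(\mu_+\mu_--M_1)h-\tfrac12U'(h_+-h_-)\Big].
\]
Here $|H|_*\le C\la^{-1/3}(|h_+|_*+|h_-|_*)$. Let $g=e^\Theta g^0$, so that $Eg=g^0$. By Lemma \ref{lembump}, $|e^{\psi_k(D)}g|_*\le C$. We solve for $h_+$ backward and for $h_-$ forward in time:
\[
h_+(t)=e^{\int_0^t\mu_+}\Pi g-\int_t^0e^{\int_{t'}^t\mu_+}H(t')dt',\qquad h_-(t)=-\int_{-5N}^te^{\int_{t'}^t\mu_-}H(t')dt'.
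\]
In the norm $\sup_Ie^{0.48\Gamma}|\cdot|_*$ both kernels are bounded by $e^{-0.02|\Gamma(t)-\Gamma(t')|}$, whose integral in $t'$ is at most $C$. So the system is a contraction, and $h$ differs from $e^{-i|D|t-\Gamma/2}\Pi g$ by at most $C\la^{-1/3}$ in this norm. The symbol of $e^{-i|D|t}\Pi-e^{-ikt}$ is bounded by $3K_3|t|\psi_k^{1/\sigma}+\psi_k/J$. We conclude that
\begin{equation}\label{happ}
|h-e^{-ikt-\Gamma/2}g|_*\le C\la^{-1/3}e^{-0.48\Gamma},\qquad|h|_*+k^{-1}|\partial_th|_*\le Ce^{-0.48\Gamma}.
\end{equation}
The field $a=\PP_bh$ and the function $q=-(\nabla_b\cdot\nabla_b)^{-1}\nabla_b\cdot Ma$ satisfy
\begin{equation}\label{aeq}
(\partial_t^2+d\partial_t+M)a+\nabla_bq=0,\qquad\nabla_b\cdot a=0.
\end{equation}

\smallskip\noindent{\it Step 3: return to the true equation.} Write $v\simeq0$ if for each $m$ we have $|(1+\psi_k(D))^mv|_{(3)}\le\la^{C_m}e^{-J}$ on $I$. This property is preserved by spatial derivatives, by $\PP$ and $\Pi$, and by multiplication by $E$, $u$ or $\nabla u$. If $|v|_{(4)}\le\la^C$, then $(1-\Pi)v\simeq0$. If in addition $v=\Pi v$, then \eqref{env} gives
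\[
\nabla(Ev)-E\nabla_bv=(\nabla E+bE)v-E(1-\Pi)(bv)\simeq0.
\]
We multiply \eqref{aeq} by $E$ and put $z=Ea$. Since $u^\flat=u$ near the support of $E$, these rules give
\[
(\partial_t^2+d\partial_t-\Delta)z+u\cdot\nabla z+z\cdot\nabla u+\nabla(Eq)\simeq0,\qquad\dv z\simeq0.
\]
Define $\mathbf w=\Pi\PP z$. Then $z-\mathbf w=(1-\Pi)z+\Pi\nabla\Delta^{-1}\dv z\simeq0$. Applying $\Pi\PP$ to the equation for $z$, and using $(1-\Pi)(u\cdot\nabla z+z\cdot\nabla u)\simeq0$, we obtain $\cL\mathbf w\simeq0$. As $\rho\le2$ and $\Gamma\le10N=o(J)$, the bound on $\cL W$ follows.

Let $\PP_0=1-e_1\otimes e_1$, so that $\PP_0g=g$. From $|\PP(p)-\PP_0|\le C\la^{-101}\psi_k^{1/\sigma}$ we get
\[
|(\PP_b-\PP_0)h|_{(3)}\le C\la^{-89}|h|_{(4)}\le C\la^{20}e^{-0.48\Gamma}.
\]
Together with $\mathbf w-E\PP_bh\simeq0$, $Eg=g^0$ and \eqref{happ}, this proves the bounds on $W-W^0$ and $W$. The last assertion follows from $\mathbf w=\Pi\PP E\PP_bh$, \eqref{happ} and $\Gamma(-5N)\ge N/2$.
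\end{proof}

\subsection{Proof of Theorem \ref{thstep}: The first assertion}

On $I$ we look for $w=W+r$, where
\[
r=-\cL^{-1}\big(\cL W+\PP\dv((W+r)\otimes(W+r))\big).
\]
By \eqref{lin} and Lemmas \ref{lembil} and \ref{lemwave}, the right side is a contraction on the set of real divergence-free fields with $[r]_{0.8}\le1$. The fixed point satisfies
\begin{equation}\label{rem}
[r]_{0.8}+[\Dm\partial_tr]_{0.8}\le C\la^{-0.9},
\end{equation}
and $u+w$ is a smooth solution of \eqref{eq} on $I$ for every $\theta$.

We take $\theta=0$ and continue $w$ backward to $t_0$ by solving
\[
(\partial_t^2+d\partial_t-\Delta)w=-\PP\dv(u\otimes w+w\otimes u+w\otimes w).
\]
Put $\mathbf e(t,p)=e^{|p|^\sigma}(|\hat w|^2+|p|^{-2}|\partial_t\hat w|^2)^{1/2}$; on $\T^3$ the zero mode of $w$ stays zero. At $t=-5N$ the Cauchy data of $w$ are those of $W$, so
\[
\norm{\mathbf e(-5N)}_{L^1\cap L^2}\le\la^Ce^{2k-0.24N}\le e^{-N/5}.
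\]
The equation gives $|\partial_t\mathbf e|\le d\,\mathbf e+(2e^{|p|^\sigma}|\hat u|+\mathbf e)*\mathbf e$. It is locally solvable in the norm $\norm{\mathbf e}_{L^1\cap L^2}$ by Picard iteration. As long as $\int_t^{-5N}\norm{\mathbf e}_{L^1}\le1$, Gronwall's inequality and \eqref{A4} yield
\begin{equation}\label{back}
\norm{\mathbf e(t)}_{L^1\cap L^2}\le e^{-N/5+N/25+1}=e^{1-0.16N}.
\end{equation}
Since $|t_0|\le\la^{1100}$, the condition on the integral never fails. So $w$ exists on $[t_0,0]$, and \eqref{back} implies \eqref{first}.

\subsection{Proof of Theorem \ref{thstep}: The second assertion}

We first identify the new stream. Let $Z=Ae^{-\Gamma}F(Kx)$. The choice of $W^0$ gives the exact identity
\[
-\partial_3\overline{W_2^0W_3^0}=\kappa^2Z.
\]
Since $[w-W^0]_{0.45}\le C\la^{-1/3}$, \eqref{alg} gives $\norm{\overline{w_2w_3}-\overline{W_2^0W_3^0}}_{0.9,4}\le C\la^{191-1/3}$. Take the mean of the second component of $\cL w=-\PP\dv(w\otimes w)$. By \eqref{LP}, \eqref{low}, \eqref{m0} and the second estimate in Lemma \ref{lembil},
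\[
P\bar w_2=\kappa^2Z+f+g,\qquad\norm{\Dm f}_{0.9,3}+\norm g_{0.8,4}\le C\la^{110.1-1/3}\le CA\la^{-1/5}.
\]
On the other hand $PZ=(U^2+dU+U')Z+(u\cdot\nabla-\Delta)Z$, and $|U(t)-U(0)|\le|t|/\la$. Thus $\norm{PZ-\kappa^2Z}_{0.8,4}\le CA/\la$.

The Cauchy data of $\bar w_2=\bar r_2$ vanish at $-5N$. Those of $Z$ are removed by a smooth cutoff in time on $[-5N,-5N+1]$, which changes $Z$ and $PZ$ by at most $CAe^{-N/10}$ in $\norm\cdot_{0.8,4}$. Lemma \ref{lemscal} therefore gives $\norm{\bar w_2-Z}_{0.8,4}\le CA\la^{-1/5}$. By \eqref{emb}, Lemma \ref{lembump} and \eqref{rem}, we have on $I$
\begin{equation}\label{mean}
\begin{gathered}
\norm{\bar w_2-Z}_{\cA}\le CA\la^{-1/5}e^{-0.8\Gamma},\qquad\norm Z_{\cA}=Z(t,0)=Ae^{-\Gamma},\\
\norm{e^{\psi(D)}\bar w_2}_{\cA}\le CAe^{-0.8\Gamma},\qquad\norm{\partial_t\bar w_2}_{L^\infty}\le C\la^{111}.
\end{gathered}
\end{equation}
The function $\psi_*(p)=|p_1/k|^\sigma+|p_2/K_2|^\sigma+|p_3/K_3|^\sigma$ is at most $\phi(j,p)$ for every $j$. Hence \eqref{A2}, \eqref{emb} and $[w]_{0.45}\le C$ give, at $\theta=0$,
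\begin{equation}\label{rest}
u+w=\bar w_2e_2+\cR,\qquad\norm{e^{\psi_*(D)}\cR}_{\cA}\le2\la+C\la^{-1}Ae^{-0.45\Gamma}\quad\text{on }I.
\end{equation}

We now check Definition \ref{defadm} for $u^+$, marking by $+$ the objects attached to $\la_+=\la^{1.1}$. We have $N_+=A$ and $A\la^{1100}=\la_+^{1100}$. So the domain and the initial time $At_0$ are as required, and $I_+$ corresponds to the old interval $[-5,0]$. We choose
\[
(e_1^+,e_2^+,e_3^+)=(e_2,e_3,e_1),\qquad U_+(t)=A^{-1}\bar w_2(t/A,0).
\]
An old frequency $p$ becomes $p/A$. In terms of its old coordinates,
\begin{equation}\label{weights}
\begin{aligned}
\psi_+(p/A)&=\Big|\frac{p_2}{\la^5K_2}\Big|^\sigma+\Big|\frac{p_3}{\la^4K_3}\Big|^\sigma+\Big|\frac{p_1}{\la^{0.9}k}\Big|^\sigma\le\la^{-0.8}\psi_*(p),\\
\ell_+(p/A)&=\la^{166.1}|p_2|+\la^{78.1}(|p_3|+|p_1|)\le C\la^{-2.9}\psi(p)^{1/\sigma}.
\end{aligned}
\end{equation}

\smallskip\noindent{\it Condition \eqref{A1}.} By \eqref{mean}, $U_+(t)=e^{U(0)t/A}+o(1)$ on $I_+$, and $|U_+'|\le C\la^{-109}$. It remains to note that $e^{-5.5}>10^{-3}$ and $\int_{-5}^0e^{1.1t}dt>0.9$.

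\smallskip\noindent{\it Condition \eqref{A2}.} By \eqref{mean} and \eqref{rest}, $\norm{u^+}_{\cA}\le U_++o(1)\le1.1U_+$, which gives the first two bounds. By \eqref{weights}, $e^{10\psi_+(p/A)}-1\le C\la^{-0.8}e^{\psi_*(p)}$. So the third quantity is at most $C\la^{-0.8}\le\la^{-0.55}=\la_+^{-1/2}$.

\smallskip\noindent{\it Condition \eqref{A3}.} In the old variables, $u^+-(U_++d/A)e_1^+$ is
\[
A^{-1}\big(\bar w_2-\bar w_2(t,0)\big)e_2+A^{-1}(\cR-de_2).
\]
The first term contributes at most $C\la^{-2.9}$, by \eqref{flat}, \eqref{mean} and \eqref{weights}. The second contributes at most $C\la^{-1}$, by \eqref{rest}, \eqref{weights} and Lemma \ref{lembump} applied to $\chi_+$.

\smallskip\noindent{\it Condition \eqref{A4}.} We must show that
\[
\int_{t_0}^{-5}\big(d+\norm{e^{|D/A|^\sigma}(u+w)}_{\cA}\big)dt\le A/50.
\]
The interval $[t_0,-5N]$ contributes at most $N/50+1=o(A)$, by \eqref{A4} and \eqref{back}. On $[-5N,-5]$ we use $|p/A|^\sigma\le\la^{-1}\psi_*(p)$. By \eqref{mean} and \eqref{rest}, this interval contributes at most $A\int_{-5N}^{-5}e^{-\Gamma}dt+o(A)$. Since $\Gamma(t)\ge\max(0.9|t|-t^2/\la,10^{-3}|t|)$, the last integral is at most $e^{-4.5}/0.9+o(1)<0.013$. This completes the proof of Theorem \ref{thstep}.

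\section{Blow-up for the original systems}

\begin{proof}[{\bf Proof of Theorem \ref{thmain}}]
Put $\la=\gamma^{1/1100}$, $d=c/(V-c)\le d_0:=1/\delta$ and $T=5N/(c\gamma)=5c^{-1}\gamma^{-10/11}$. A field $u$ solves \eqref{eq} if and only if
\begin{equation}\label{phys}
\nu\gamma\,u\big(c\gamma(t-T),\gamma x\big)
\end{equation}
solves the equations in \eqref{hns}. The datum $f$ corresponds to $u_*(x)=f(x/\gamma)/(\nu\gamma)$, and $\norm{u_*}_{L^\infty}=1+d$. This maximum is attained, so we may choose the origin and the frame such that $u_*(0)=(1+d)e_1$. In this proof $C$ may also depend on $r_0$ and $R$.

We first show that the solution $u$ of \eqref{eq} with data $(u_*,0)$ at $t_0=-5N$ is $\la$-admissible with $U=1$. Let $\varrho(t)$ decrease linearly from $r_0/2$ to $r_0/4$ on $I$, and use the norm
\[
\norm g_\sharp=\int\sup_{t\in I}e^{\varrho(t)|\gamma p|^\sigma}|\hat g(t,p)|\,dp,\qquad\text{so that }\norm{u_*}_\sharp\le C.
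\]
For solutions of $X''+dX'+|p|^2X=0$, the quantity $|X'|^2+|p|^2|X|^2$ is nonincreasing. Hence the free evolution of $(u_*,0)$ differs from $u_*$ by a multiplier bounded by $5N|p|$, and so by at most $CN/\gamma$ in $\norm\cdot_\sharp$. For the same reason the Duhamel kernel, multiplied by $|p|$, is bounded by $\min(1,5N|p|)\le(5N|p|)^\sigma$. The bilinear term in Duhamel's formula thus has norm at most
\[
\sup_{t,p}\int_{-5N}^t(5N|p|)^\sigma e^{(\varrho(t)-\varrho(t'))|\gamma p|^\sigma}dt'\le CN(N/\gamma)^\sigma=C\la^{-899}.
\]
The contraction principle gives a solution on $I$ with $\norm{u-u_*}_\sharp\le\la^{-800}$. By uniqueness in $L^\infty_t\cA$ and \eqref{crit}, it is the $H^\infty$ solution. Since $\psi(p)\le\la^{-800}|\gamma p|^\sigma$ and $\ell(p)\le\la^{-800}|\gamma p|$, we obtain \eqref{A2}, and also \eqref{A3} with the help of \eqref{flat}. Conditions \eqref{A1} and \eqref{A4} are trivial.

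For $\gamma_*$ large we can now iterate Theorem \ref{thstep}. Put $\la_n=\la^{(1.1)^n}$, $N_n=\la_n^{100}$ and $\gamma_n=N_n^{11}$. We obtain a $\la_n$-admissible solution for each $n\ge0$. Formula \eqref{phys}, with $\gamma_n$ in place of $\gamma$, turns it into a solution $u^{(n)}$ of \eqref{hns}, with the same $\tau,\nu$ and on the same set $[0,T]\times\Omega$. By \eqref{A1} and \eqref{A3},
\begin{equation}\label{large}
|u^{(n)}(T,0)|\ge\nu\gamma_n/2\longrightarrow+\infty.
\end{equation}
We have $|\gamma_np|^{1/13}\le N_n^{12/13}+|p|^{12/13}$ and $12/13<\sigma$. Therefore \eqref{first} gives
\begin{multline*}
\norm{(u^{(n+1)}-u^{(n)})(0)}_{G^{13}}+c^{-1}\norm{\partial_t(u^{(n+1)}-u^{(n)})(0)}_{G^{13}}\\
\le C\nu\gamma_n^{1/2}\exp\big(N_n^{12/13}-N_n/7\big)\le\nu e^{-N_n/8}.
\end{multline*}
As $N_0=\gamma^{1/11}$, these bounds add up to at most $\nu\exp(-\gamma^{1/12})$. So the data of $u^{(n)}$ converge in every Sobolev space to a pair $(u_0,u_1)$ at the stated distance from $(f,0)$.

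If the lifespan $T^*$ of this pair were larger than $T$, continuous dependence would make $u^{(n)}(T)$ bounded in $H^3$, contradicting \eqref{large}. Hence $T^*\le T$, and \eqref{crit} completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ththin}}]
The pair $(u^\eps,v^\eps)$ solves \eqref{thin} if and only if $(\eps^{-1}u^\eps,v^\eps)(t,\eps x,y)$ solves the equations in \eqref{hns} with $\tau=\nu=1$. The field $f=(\eps^{-1}u_0,v_0)(\eps x,y)$ has $V$ comparable to $1/\eps$, and $\norm{e^{r_0|D|^\sigma}f}_{\cA}\le C/\eps$. So Theorem \ref{thmain} applies for small $\eps$, with $\delta=1$, fixed $R$, and $\gamma$ comparable to $1/\eps$. Returning to the original variables multiplies frequencies by at most $1/\eps$, and $|p/\eps|^{1/26}\le|p|^{1/13}+\eps^{-1/13}$. The perturbation therefore has $G^{26}$ norm at most $\exp(\eps^{-1/13}-\gamma^{1/12})\le\exp(-\eps^{-1/13})$.
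\end{proof}

\section{Lifespan below the wave speed}

It remains to prove Theorem \ref{thsub}. Replacing $u$ by $c^{-1}u(t/c,x)$, we may assume $c=1$ and $\tau=\nu\le1$. We use the energy of \cite{BNP} at the level of $H^3$. With $u_\alpha=\partial^\alpha u$, set
\[
\cE=\sum_{|\alpha|\le3}\Big(\tfrac14\norm{u_\alpha}_{L^2}^2+\tfrac14\norm{u_\alpha+2\nu\partial_tu_\alpha}_{L^2}^2+\nu^2\norm{\nabla u_\alpha}_{L^2}^2\Big).
\]
Apply $\partial^\alpha$ to \eqref{hns} and test with $u_\alpha+2\nu\partial_tu_\alpha$. Since $\norm{[\partial^\alpha,u\cdot\nabla]u}_{L^2}\le C\norm u_{H^3}^2$, we get
\[
\cE'+\nu\sum_{|\alpha|\le3}\Big(\norm{\partial_tu_\alpha}_{L^2}^2+\norm{\nabla u_\alpha}_{L^2}^2+2(u\cdot\nabla u_\alpha,\partial_tu_\alpha)_{L^2}\Big)\le C\cE^{3/2}.
\]
The sum is nonnegative as long as $\norm u_{L^\infty}\le1$. Under this condition $\cE\le C(R)$ for $t\le T_1(R)$. Then $(\nu\partial_t+1)\partial_tu=\nu\Delta u-\PP(u\cdot\nabla u)$ is bounded by $C(R)$ in $L^2$, and hence so is $\partial_tu$. By interpolation,
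\[
\norm{u(t)-u_0}_{L^\infty}\le C\norm{u(t)-u_0}_{L^2}^{1/2}\norm{u(t)-u_0}_{H^3}^{1/2}\le C(R)\,t^{1/2}.
\]
A continuity argument keeps $\norm u_{L^\infty}\le1-\delta/2$ up to a time $T_0(\delta,R)$. By \eqref{crit}, $T^*\ge T_0$, which proves Theorem \ref{thsub}.

\appendix
\section{Some computations}\label{secap}

\begin{proof}[{\bf Proof of Lemma \ref{lembump}}]
Integrating by parts and optimizing the order gives $|\hat G(\xi)|\le CC_1e^{-2c_2|\xi|^{1/s}}$, where $C$ and $c_2>0$ depend on $C_2$. The Fourier transform of $g$ on $\Omega_\la$ is the restriction of $(\det L)^{-1}\hat G(L^{-1}(p-p_0))$ to the dual group. Since $\psi(q)\le3|L^{-1}q|^\sigma$ and $\sigma<1/s$,
\[
e^{10\psi(p-p_0)}|\hat g(p)|\le CC_1(\det L)^{-1}\exp\big(-c_2|L^{-1}(p-p_0)|^{1/s}\big).
\]
The lattice spacing $2\pi\la^{-1100}$ is smaller than every $L_i$. So the right side varies by a bounded factor on each cell, and sums are comparable to integrals. This proves the first assertion.

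For \eqref{flat} we write
\[
\chi(x)(e^{ip\cdot x}-1)=\int_0^1i(p\cdot x)\chi(x)e^{i\eta p\cdot x}d\eta.
\]
The functions $\la^{-251}x_1\chi$, $\la^{-171}x_2\chi$ and $\la^{-171}x_3\chi$ are fixed Gevrey bumps in the variable $y/\la$. By the first assertion with $p_0=\eta p$, and the subadditivity of $\psi$,
\[
\norm{e^{10\psi(D)}[\chi(e^{ip\cdot x}-1)]}_{\cA}\le C\ell(p)e^{10\psi(p)}.
\]
Integrating against $|\hat h(p)|\,dp$ gives \eqref{flat}.
\end{proof}

\begin{proof}[{\bf Proof of \eqref{env}}]
For real $y_i$ and complex $\zeta$ with $|\zeta|\le1$, we have ${\rm Re}(y_i+\zeta)^{102}\ge\frac12y_i^{102}-C$. Cauchy's inequalities give $|\partial_y^\alpha e^{-\Theta}|\le C\alpha!\,e^{-\Theta/2}$. By Leibniz' formula, $E$ as a function of $y$ satisfies the hypothesis of Lemma \ref{lembump} with $C_1,C_2$ independent of $\la$.

Next, $\nabla E+bE=e^{-\Theta}\nabla_x[\chi_0(y/\la)]$ is supported where $\Theta\ge\la^{102}$. The same argument applies to it with $C_1=Ce^{-\la^{102}/4}$. Finally, each component of $b$ is a fixed Gevrey bump in $y/\la$ multiplied by $K_1\la^{101}$ or $K_2\la^{101}$, and both factors are at most $\la^{-69}$.
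\end{proof}

\end{document}
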